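\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}

\begin{document}

\title[The degenerate Minkowski problem]{Singular solutions to the Minkowski problem with smooth nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $n \geq 3$ we give a smooth nonnegative function $K$ on $\mathbb{S}^n$, with four zeros, such that the convex body in $\mathbb{R}^{n+1}$ with Gauss curvature $K$ is not $C^1$. When $n \geq 4$ the function $K$ is a polynomial. We also prove that the body is always $C^1$ if the zeros of $K$ are nondegenerate.
\end{abstract}
\maketitle

\section{Introduction}
The regularity of convex hypersurfaces whose prescribed curvature is allowed to vanish has been studied at length, notably in the problems of Weyl and Alexandrov (\cite{GL1}, \cite{HZ}, \cite{GL2}, \cite{W}). Here we take up the Minkowski problem, in which the Gauss curvature is prescribed as a function of the normal. We say that a convex body $\Omega \subset \R^{n+1}$ has Gauss curvature $K \geq 0$ if its surface area measure satisfies
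\begin{equation}\label{Mink}
dS_{\Omega} = \frac{d\omega}{K},
\end{equation}
where $\omega$ is the standard measure on $\Sn$. If $K$ is bounded, $1/K$ is integrable and $\int \nu\, K^{-1}\,d\omega = 0$, then such a body exists and is unique up to translation. It is smooth when $K$ is smooth and positive (\cite{N}, \cite{P}, \cite{CY}).

For smooth data with nonnegative curvature, the Weyl problem has $C^{1,1}$ solutions (\cite{GL1}, \cite{HZ}). So does the Alexandrov problem, under an additional hypothesis in high dimensions (\cite{GL2}). It is natural to ask whether solutions to (\ref{Mink}) with smooth $K \geq 0$ are likewise $C^{1,1}$, or at least $C^1$. To our knowledge this has not been decided. We show that the answer is no in every dimension $n \geq 3$:

\begin{thm}\label{Main}
Let $n \geq 3$ and let $k$ be an integer with $1 \leq k < \frac{n}{2}$. There is an even function $K \in C^{\infty}(\Sn)$, with $K \geq 0$ and $1/K \in L^1(\Sn)$, such that the convex body with Gauss curvature $K$ has a boundary point at which the outer unit normals form a $k$-dimensional spherical cap. The zero set of $K$ consists of two spheres of dimension $k-1$. If $2k \leq n-2$, then $K$ can be taken to be a polynomial.
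\end{thm}

\noindent For $k = 1$ we obtain a body that is not $C^1$, whose curvature vanishes in exactly four directions and is a polynomial if $n \geq 4$. The closest earlier examples are those of Mooney \cite{M3} and Mooney--Rakshit \cite{MR}, who built solutions to $\det D^2u = 1 + \sum a_q\delta_q$ that are affine between the masses. Rakshit and Sen \cite{RS} treated singular measures carried by sets of positive dimension. In terms of (\ref{Mink}) these correspond to surface area measures with a singular part, such as those of bodies with facets. Convex functions with bounded Monge-Amp\`{e}re measure and a crease that ends in the interior were found in \cite{M2}, without smoothness of the curvature.

\begin{rem}
The range of $k$ is optimal. If $K$ is bounded, then the normals at a point form a set of dimension less than $\frac{n}{2}$ (\cite{C2}, see also \cite{M1}). In particular the body is $C^1$ when $n = 2$, which goes back to Alexandrov \cite{A}.
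\end{rem}

\begin{rem}
Writing $\partial \Omega$ as a graph leads to an equation $\det D^2v = \psi(\nabla v)$ with $\psi \geq 0$ smooth. The degeneracy lies in the gradient variable, so the $C^{1,1}$ theory for $\det D^2v = f(x) \geq 0$ (see \cite{GTW}) does not apply.
\end{rem}

To prove Theorem \ref{Main} we show that the support function of the body is linear between the zeros of $K$. As in \cite{M3} and \cite{MR}, this comes from comparison with a barrier of Pogorelov type. In those papers the solution has conical growth at the Dirac masses. We have no masses, and the blow-up of $1/K$ works against the comparison, since the barrier has to dominate it. We therefore concentrate $1/K$ along a paraboloid that bends away from the region between the zeros. This forces the support function to grow faster than the barrier in the transversal directions, while between the zeros the density is bounded by the inverse square of a distance.

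The zeros in our examples are degenerate minima of $K$. In Theorem \ref{Morse} we show that some degeneracy is necessary: if $K \in C^2(\Sn)$ has positive definite Hessian at each zero, then the body is $C^1$.

\begin{rem}
In our example with $n = 3$ the Hessian of $K$ has just one vanishing eigenvalue at each zero. That example is not real analytic, and we do not know whether an analytic one exists when $n = 3$.
\end{rem}

Section \ref{Prelim} collects the tools, among them the barriers and a growth estimate. In Section \ref{Curv} we define a sequence of curvature functions and prove estimates that are uniform along it. We deduce Theorem \ref{Main} in Section \ref{MainProof}. Section \ref{Nondeg} treats nondegenerate zeros.

\section{Preliminaries}\label{Prelim}

Below we review the Monge-Amp\`{e}re measure and its relation to (\ref{Mink}), write down the barriers, and prove a growth estimate and two volume estimates.

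\subsection{Monge-Amp\`{e}re Measure}
The Monge-Amp\`{e}re measure of a convex function $u$ is defined by $Mu(E) = |\partial u(E)|$. It equals $\det D^2u\,dX$ wherever $u$ is $C^2$. We write $Mu \leq f$ for $Mu \leq f\,dX$. Locally uniform convergence of convex functions implies weak convergence of these measures. The comparison principle states that if $u,\,w \in C(\overline{U})$ are convex on a bounded convex domain $U$, with $Mu \leq Mw$ in $U$ and $u \geq w$ on $\partial U$, then $u \geq w$ in $U$. We refer to \cite{Gut} for both facts. We also use Caffarelli's localization theorem \cite{C1}:

\begin{prop}\label{Localization}
Let $u \geq 0$ be convex on a convex domain $U \subset \R^n$, with $0 < \lambda \leq Mu \leq \Lambda$ in $U$. If $\{u = 0\}$ contains more than one point, then it has no extremal point in $U$.
\end{prop}

\subsection{Support Functions}\label{Support}
A convex body is a compact convex set with nonempty interior. By Minkowski's theorem, an even finite Borel measure on $\Sn$ that is not concentrated on a great subsphere is the surface area measure of exactly one origin-symmetric convex body (see \cite[Chapter 8]{S}). By uniqueness, this body inherits every orthogonal symmetry of the measure.

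Let $h$ be the support function of a convex body $\Omega \subset \R^{n+1}$. For $X \in \R^n$ set
$$u(X) := h(X,\,1), \qquad \nu(X) := \frac{(X,\,1)}{\sqrt{1+|X|^2}}.$$
Then $\partial u(X)$ is the projection to $\R^n$ of the face of $\Omega$ with normal $\nu(X)$, so
\begin{equation}\label{Chart}
Mu(E) = \int_{\nu(E)} \nu_{n+1}\,dS_{\Omega}.
\end{equation}
If (\ref{Mink}) holds, this reads
\begin{equation}\label{ChartEq}
Mu = \frac{(1+|X|^2)^{-\fr{n+2}{2}}}{K(\nu(X))}.
\end{equation}

Let $N(q)$ denote the set of outer unit normals at $q \in \partial \Omega$. The boundary is $C^1$ if and only if each $N(q)$ is a single vector. Given $q$, we can choose coordinates so that $q = 0$ and the negative $e_{n+1}$-axis meets the interior of $\Omega$. Then $u \geq 0$, the set $\{u = 0\}$ is compact and convex, and
$$N(q) = \nu(\{u = 0\}).$$
Thus, if $N(q)$ has more than one element and $X$ is an extremal point of $\{u = 0\}$, then by Proposition \ref{Localization} the function $K$ is not bounded between positive constants near $\nu(X)$.

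The following bound is a version of one in \cite{CY}.

\begin{lem}\label{Radii}
Let $\Omega$ be an origin-symmetric convex body with $S_{\Omega}(\Sn) \leq \Lambda$ and $\int |e \cdot \nu|\,dS_{\Omega} \geq \Lambda^{-1}$ for all $e \in \Sn$. Then $B_{1/L} \subset \Omega \subset B_L$ for some $L = L(n,\,\Lambda) \geq 1$.
\end{lem}
\begin{proof}
Let $R e$, with $|e| = 1$, be a point of $\Omega$ farthest from the origin. Then $h(\nu) \geq R|e \cdot \nu|$, so
$$(n+1)|\Omega| = \int h\,dS_{\Omega} \geq R\,\Lambda^{-1},$$
and the isoperimetric inequality bounds $R$. Next let $r = h(e')$ be the minimum of $h$ on $\Sn$, and let $e''$ be a unit vector orthogonal to $e'$. The projection of $\Omega$ along $e''$ has area at most $2r(2R)^{n-1}$. By Cauchy's formula this area is $\frac{1}{2}\int |e'' \cdot \nu|\,dS_{\Omega}$, which bounds $r$ from below.
\end{proof}

\subsection{Barriers}\label{Barriers}
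Let $1 \leq k < \frac{n}{2}$ and put
$$m := n-k \geq 2.$$
We write $X = (x,\,y) \in \R^m \times \R^k$. For $\epsilon \in (0,\,\frac{1}{2}]$ so small that
$$b := \frac{2m - 3\epsilon}{n} > 1,$$
we define on $\{|y| \leq 1\}$ the function
\begin{equation}\label{BarrierDef}
w(x,\,y) := |x|^b\varphi(y), \qquad \varphi(y) := 1 + \frac{b+1}{b-1} - (1-|y|^2)^{\epsilon}.
\end{equation}
This has the form of the examples of Pogorelov \cite{P} and Caffarelli \cite{C2}, with a profile whose second derivatives blow up at $|y| = 1$.

\begin{lem}\label{BarrierLem}
The function $w$ is continuous and convex on $\{|y| \leq 1\}$, and it vanishes for $x = 0$ and is positive otherwise. In $\{|y| < 1\}$ it satisfies
$$Mw \geq (2\epsilon)^k\,|x|^{-3\epsilon}\,(1-|y|^2)^{\epsilon - 2}.$$
\end{lem}
\begin{proof}
Write $r = |x|$ and $d = 1-|y|^2$. We have
$$\nabla \varphi = 2\epsilon d^{\epsilon - 1}y, \qquad D^2\varphi = 2\epsilon d^{\epsilon - 1}I + 4\epsilon(1-\epsilon)d^{\epsilon - 2}\,y \otimes y.$$
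Since $\epsilon \leq \frac{1}{2}$, the radial eigenvalue of $D^2\varphi$ is at least $2\epsilon d^{\epsilon - 2}$. The other eigenvalues are at least $2\epsilon$. Hence
$$\det D^2\varphi \geq (2\epsilon)^kd^{\epsilon - 2}, \qquad \nabla\varphi \cdot (D^2\varphi)^{-1}\nabla \varphi \leq 2\epsilon d^{\epsilon} \leq 1.$$
For $r > 0$ the Hessian of $w$ has the eigenvalue $br^{b-2}\varphi \geq r^{b-2}$ in the $m-1$ angular directions in $x$. In the remaining directions it is
$$\begin{pmatrix} b(b-1)r^{b-2}\varphi & br^{b-1}\nabla\varphi^T \\ br^{b-1}\nabla \varphi & r^bD^2\varphi \end{pmatrix}.$$
The Schur complement of the lower right block is at least
$$br^{b-2}\big((b-1)\varphi - b\big) \geq r^{b-2}.$$
Therefore $D^2w > 0$ and $\det D^2w \geq r^{(b-2)m + bk}\det D^2\varphi$. The exponent of $r$ is $nb - 2m = -3\epsilon$. Finally, $\{x = 0\}$ has codimension at least two, so every segment in $\{|y| \leq 1\}$ is a limit of segments in $\{|y| < 1\}$ that avoid it. Thus $w$ is convex.
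\end{proof}

\subsection{A Growth Result}
The next result turns a lower bound for the mass of the thin sets
$$Q_{\rho} := \{(x,\,y) : |x| \leq \rho,\ 1 \leq |y| \leq 1 + \rho^2\}$$
into a pointwise lower bound on the cylinder $\{|y| = 1\}$.

\begin{prop}\label{Growth}
Let $u$ be a convex $L$-Lipschitz function on $\R^m \times \R^k$ that is even in $x$ and radial in $y$, with $u(0,\,y) = 0$ for $|y| = 1$. Suppose that for some $a > 0$ and $\rho_0 \in (0,\,1)$ we have
$$Mu(Q_{\rho}) \geq a\rho^{\kappa} \quad \text{for } 0 < \rho \leq \rho_0.$$
Suppose also that one of the following holds:
\begin{enumerate}
\item[(i)] $\kappa = 1$, $u$ is radial in $x$, and $b_0 := 1 + \frac{1}{m}$;
\item[(ii)] $0 < \kappa < 1$ and $b_0 := \frac{1}{1-\kappa}$.
\end{enumerate}
Then there is $c = c(n,\,k,\,L,\,a,\,\kappa,\,\rho_0) > 0$ such that
$$u(x,\,y) \geq c\,\min\{|x|,\,1\}^{b_0} \quad \text{for } |y| = 1.$$
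\end{prop}
\begin{proof}
For $|y| = 1$ put $H(x) := u(x,\,y)$, which does not depend on $y$. As $H$ is even and convex, it is nondecreasing along rays from the origin. It is therefore enough to treat small $|x|$. In what follows $(x,\,y) \in Q_{\rho}$ and $(p,\,p') \in \partial u(x,\,y)$, so that $|(p,\,p')| \leq L$.

In case (i) we regard $H$ as a function of $|x|$. For every unit vector $e \in \R^m$ we have
$$u(x,\,y) \geq u(0,\,y) \geq -L\rho^2, \qquad u(x + \rho e,\,y) \leq H(2\rho) + L\rho^2.$$
Hence $\rho|p| \leq H(2\rho) + 2L\rho^2$, and
$$a\rho \leq |\partial u(Q_{\rho})| \leq C(n)L^k\left(\frac{H(2\rho) + 2L\rho^2}{\rho}\right)^m.$$
This gives $H(2\rho) \geq c\rho^{1+1/m} - 2L\rho^2$. Since $m \geq 2$, the claim follows for small $\rho$.

In case (ii) we fix a unit vector $e \in \R^m$ and $r > 0$. The point $(x,\,y)$ lies within $2\rho$ of $(0,\,y/|y|)$, where $u$ vanishes. The subgradient inequality thus gives
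$$H(re) = u(\pm re,\,y/|y|) \geq \pm r\,p \cdot e - 4L\rho.$$
So $\partial u(Q_{\rho})$ lies in the intersection of $\overline{B_L}$ with a slab of width $2(H(re) + 4L\rho)/r$. Comparing volumes, we obtain
$$H(re) \geq c_1r\rho^{\kappa} - 4L\rho$$
for some $c_1(n,\,L,\,a) > 0$. For small $r$ we may choose $\rho$ with $\rho^{1-\kappa} = c_1r/(8L)$. Then $H(re) \geq 4L\rho = c\,r^{b_0}$.
\end{proof}

\subsection{Volume Estimates}
The following standard estimates are needed only in Section \ref{Nondeg}. Here we write $X = (x,\,s) \in \R^{n-1} \times \R$, and a slice of a set is its intersection with a hyperplane $\{s = \text{const.}\}$.

\begin{lem}\label{Volume}
Let $D \subset \R^n$ be a bounded convex domain and let $v \in C(\overline{D})$ be convex.
\begin{enumerate}
\item[(i)] If $0 \leq v \leq t$ and $Mv \geq \lambda > 0$ in $D$, then $|D| \leq C(n,\,\lambda)\,t^{n/2}$.
\item[(ii)] Assume that $v = 0$ on $\partial D$ and that $D \subset \{s < T\}$. If the slice of $D$ through a point $X_0 = (x_0,\,s_0) \in D$ has area $V$, then
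$$|v(X_0)|^n \leq C(n)\,(T - s_0)\,V\,Mv(D).$$
\end{enumerate}
\end{lem}
\begin{proof}
For (i), let $E$ be the John ellipsoid of $D$, shrunk by a factor of two about its center. Then $|D| \leq C|E|$ and $\lambda|E| \leq |\partial v(E)| \leq Ct^n/|E|$.

Part (ii) is a form of Alexandrov's estimate. Let $D^{\circ}$ be the polar of $D - X_0$. Comparison with a cone shows that $Mv(D) \geq |v(X_0)|^n|D^{\circ}|$. The set $D^{\circ}$ contains a vertical segment of length $1/(T - s_0)$. Its vertical projection is the polar of the slice of $D - X_0$ through the origin. This polar has area at least $c(n)/V$, by John's lemma applied to the difference body of the slice. By Steiner symmetrization, $|D^{\circ}|$ is at least $\frac{1}{n}$ times the product of this length and this area.
\end{proof}

\section{Curvature Functions}\label{Curv}
We fix $1 \leq k < \frac{n}{2}$ and $m = n-k$, and we write points of $\Sn$ as
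$$\nu = (\xi,\,\eta,\,\zeta) \in \R^m \times \R^k \times \R, \qquad \xi = (\xi_1,\,\xi') \in \R \times \R^{m-1}.$$
On $\Sn$ we define
$$P := 2|\eta|^2 - 1 = |\eta|^2 - \zeta^2 - |\xi|^2, \qquad g := -P - \tfrac{1}{2}|\xi|^2.$$
Note that $1 + g = \frac{3}{2}|\xi|^2 + 2\zeta^2 \geq 0$. We choose a function $K_*$ and exponents $\kappa,\,b_0$ as follows.

\vspace{1mm}

{\bf Case (i): $2k \leq n-2$.} Here $m \geq 3$, and we take
$$K_* := P^2 + |\xi|^{2m-2}, \qquad \kappa := 1, \qquad b_0 := 1 + \frac{1}{m}.$$

{\bf Case (ii): $2k = n-1$.} We take
$$K_* := P^2 + \xi_1^2 + \exp\left(-|\xi'|^{-\gamma}\right), \qquad \kappa := \frac{1}{n+2}, \qquad b_0 := \frac{1}{1-\kappa},$$
where $\gamma := m - 1 - \kappa > 0$ and the exponential is extended by zero to $\xi' = 0$.

\vspace{1mm}

\noindent In both cases
\begin{equation}\label{Exponent}
1 < b_0 < \frac{2m}{n}.
\end{equation}
Indeed, in the first case $(m+1)n \leq (m+1)(2m-2) < 2m^2$, and in the second case $b_0 = \frac{n+2}{n+1} < \frac{n+1}{n} = \frac{2m}{n}$. For integers $j \geq 1$ we let
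\begin{equation}\label{KDef}
K_j := \left(1 + (1+g)^j\right)K_*.
\end{equation}
These functions are smooth and nonnegative, and they are polynomials in case (i). They vanish exactly on the pair of $(k-1)$-spheres
$$Z := \{\xi = 0,\ |\eta|^2 = \zeta^2 = 1/2\}.$$
They are even in $\xi$ and in $\zeta$, and radial in $\eta$. In case (i) they are also radial in $\xi$.

\begin{ex}
For $n = 4$ and $k = 1$ we have
$$K_j = \left(1 + \left(\tfrac{3}{2}|\xi|^2 + 2\zeta^2\right)^j\right)\left((2\eta^2 - 1)^2 + |\xi|^4\right).$$
\end{ex}

\begin{ex}
For $n = 3$ and $k = 1$ the formula is the same, with $|\xi|^4$ replaced by $\xi_1^2 + \exp(-|\xi_2|^{-4/5})$.
\end{ex}

The aim of this section is the following result. The constants $c,\,C > 0$ here and in Section \ref{MainProof} never depend on $j$.

\begin{prop}\label{Uniform}
Each $1/K_j$ is integrable. Let $\Omega_j$ be the origin-symmetric body with Gauss curvature $K_j$, let $h_j$ be its support function, and let $u_j := h_j(\cdot,\,1)$. There are constants $L \geq 1$, $a > 0$ and $\rho_0 \in (0,\,1)$, independent of $j$, such that
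$$B_{1/L} \subset \Omega_j \subset B_L \qquad \text{and} \qquad Mu_j(Q_{\rho}) \geq a\rho^{\kappa} \quad \text{for } 0 < \rho \leq \rho_0.$$
\end{prop}
\begin{proof}
Near $Z$, in each of the hemispheres $\{\pm\zeta > 0\}$, we use $(\xi,\,P,\,\eta/|\eta|)$ as coordinates. In these coordinates $d\omega$ is comparable to the product measure. In case (i) we have
$$\int_{\R} \frac{dP}{K_*} = \pi|\xi|^{1-m},$$
which is locally integrable on $\R^m$. In case (ii) we have
\begin{equation}\label{LogMass}
\iint_{\{P^2 + \xi_1^2 \leq \sigma^2\}} \frac{dP\,d\xi_1}{K_*} = \pi\log\left(1 + \sigma^2\exp\left(|\xi'|^{-\gamma}\right)\right).
\end{equation}
For $\sigma \leq 1$ this is at most $\pi(1 + |\xi'|^{-\gamma})$, which is locally integrable on $\R^{m-1}$. Thus $1/K_* \in L^1(\Sn)$.

We now observe that
\begin{equation}\label{Compare}
K_j \geq K_* \text{ on } \Sn, \qquad K_j \leq 2K_* \text{ on } \{g \leq 0\}.
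\end{equation}
The first inequality shows that $\Omega_j$ exists and has bounded surface area. Since $\{g \leq 0\}$ has nonempty interior, the second gives $\int |e \cdot \nu|\,dS_{\Omega_j} \geq c$ for all $e \in \Sn$. Lemma \ref{Radii} then provides $L$.

For small $\rho$ let
$$E_{\rho} := \left\{|\xi| \leq \rho,\ |P| \leq \tfrac{1}{2}|\xi|^2,\ \zeta > 0\right\} \subset \{g \leq 0\}.$$
We claim that
\begin{equation}\label{MassE}
\int_{E_{\rho}} \frac{d\omega}{K_*} \geq c\rho^{\kappa}.
\end{equation}
In case (i), since $m \geq 3$, we may restrict the integral to $|P| \leq \frac{1}{2}|\xi|^{m-1}$. There $K_* \leq 2|\xi|^{2m-2}$, so the integral is at least
$$c\int_{\{|\xi| \leq \rho\}}|\xi|^{1-m}\,d\xi = c\rho.$$
In case (ii) we restrict it to the set where
$$\rho/4 \leq |\xi'| \leq \rho/2, \qquad P^2 + \xi_1^2 \leq \sigma^2, \qquad \sigma := \rho^2/32.$$
For such $\xi'$ and $\sigma$, the right side of (\ref{LogMass}) is at least $\pi(\rho^{-\gamma} + 2\log\sigma)$, which exceeds $\rho^{-\gamma}$ when $\rho$ is small. Integrating in $\xi'$ gives the lower bound $c\rho^{m-1-\gamma} = c\rho^{\kappa}$. This proves (\ref{MassE}).

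For small $\rho$ we have $\zeta \geq \frac{1}{2}$ on $E_{\rho}$. The corresponding points $(x,\,y) = (\xi,\,\eta)/\zeta$ therefore satisfy
$$|x| \leq 2\rho, \qquad 0 \leq |y|^2 - 1 = \frac{P + |\xi|^2}{\zeta^2} \leq 6\rho^2,$$
so $E_{\rho} \subset \nu(Q_{2\rho})$. By (\ref{Chart}), (\ref{Compare}) and (\ref{MassE}),
$$Mu_j(Q_{2\rho}) \geq \tfrac{1}{2}S_{\Omega_j}(E_{\rho}) \geq c\rho^{\kappa},$$
as required.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{MainProof}
We now show that $K = K_j$ has the desired properties once $j$ is large.

\begin{proof}[{\bf Proof of Theorem \ref{Main}}]
The body $\Omega_j$ has the symmetries of $K_j$. Hence $u_j$ is even in $x$ and radial in $y$, and it is radial in $x$ in case (i). Let $l_j$ be the value of $u_j(0,\,y)$ for $|y| = 1$, and put
$$u := u_j - l_j.$$
By Proposition \ref{Uniform}, the function $u$ is $L$-Lipschitz and $u \geq |x|/L - 2L$. We let
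$$R := L(2L+1), \qquad U := \{|x| < R,\ |y| < 1\}.$$
Then $u \geq 1$ on $\{|x| = R\}$. Propositions \ref{Uniform} and \ref{Growth} give
$$u \geq c|x|^{b_0} \quad \text{on } \{|x| \leq R,\ |y| = 1\}.$$
Using (\ref{Exponent}), we fix $\epsilon \in (0,\,\frac{1}{2}]$ such that $b = (2m - 3\epsilon)/n \geq b_0$, and we let $w$ be the barrier (\ref{BarrierDef}). Since $w \leq C|x|^{b_0}$ on $\overline{U}$, there is $\theta > 0$, independent of $j$, such that
\begin{equation}\label{Boundary}
u \geq \theta w \quad \text{on } \partial U.
\end{equation}

Next we estimate $Mu$ in $U$. Let $X = (x,\,y) \in U$ and $d = 1 - |y|^2$. At $\nu(X)$ we have
$$-P = \frac{d + |x|^2}{1 + |X|^2}, \qquad g = \frac{d + \frac{1}{2}|x|^2}{1 + |X|^2} \geq c|x|^2.$$
It follows that
$$K_* \geq c\,(d + |x|^2)^2 \geq c\,d^{2-\epsilon}|x|^{2\epsilon}, \qquad 1 + (1+g)^j \geq 1 + cj|x|^2 \geq (cj|x|^2)^{\epsilon/2}.$$
Inserting these bounds into (\ref{ChartEq}) gives
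$$Mu \leq Cj^{-\epsilon/2}\,|x|^{-3\epsilon}\,d^{\epsilon - 2} \quad \text{in } U.$$
By Lemma \ref{BarrierLem}, for all large $j$ we thus have $Mu \leq M(\theta w)$ in $U$. The comparison principle and (\ref{Boundary}) yield
\begin{equation}\label{Above}
u \geq \theta w \quad \text{in } U.
\end{equation}
On the other hand, $u(0,\,y) \leq 0$ for $|y| \leq 1$ by convexity. Therefore $u$ vanishes on the disc $\{x = 0,\ |y| \leq 1\}$.

It remains to interpret this for $\Omega_j$. The face with normal $e_{n+1}$ is convex and symmetric about the $e_{n+1}$-axis, and it lies at height $u_j(0) = l_j$. It thus contains $q := l_je_{n+1}$. As in Section \ref{Support}, the set $\{u = 0\}$ is compact and convex, and $N(q) = \nu(\{u = 0\})$. This set contains the origin, so by (\ref{Above}) it lies in $\{x = 0\}$. By symmetry it is a $k$-dimensional disc centered at the origin, of radius at least one. Its extremal points correspond to zeros of $K_j$, so the radius is one. We conclude that
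$$N(q) = \{\xi = 0,\ |\eta| \leq \zeta\} \cap \Sn,$$
which is a $k$-dimensional spherical cap.
\end{proof}

\begin{rem}
The singularity comes from an interaction between zeros. Let $k = 1$, so that $Z = \{\pm\nu_1,\,\pm\nu_2\}$, and put $f = 1/K$ and $\delta = \frac{1}{2}\inf f$. Take a smooth even function $\chi$ with values in $[0,\,1]$ that equals $1$ near $\nu_1$ and $0$ near $\nu_2$. Then $f$ is the sum of
$$\delta + \chi(f - 2\delta) \quad \text{and} \quad \delta + (1-\chi)(f - 2\delta).$$
Each of these densities is bounded below, and is locally bounded away from one antipodal pair. A set $N(q)$ with more than one element lies in an open hemisphere and has at least two extremal points. So by Section \ref{Support} each density belongs to a $C^1$ body. Thus our example is the Blaschke sum of two $C^1$ bodies.
\end{rem}

\begin{rem}
Only bounds and symmetries of $K_j$ entered the comparison argument. For large $j$, the body is therefore singular for every Borel function $K$ with the same symmetries and $K_j \leq K \leq 2K_j$. We make no claim about perturbations that break the symmetry.
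\end{rem}

\section{Nondegenerate Zeros}\label{Nondeg}
In this last section we show that zeros of exactly quadratic order cannot produce singular points, however they are placed. No symmetry is assumed.

\begin{thm}\label{Morse}
Let $n \geq 3$ and let $\Omega \subset \R^{n+1}$ be a convex body with Gauss curvature $K$. Assume that for some finite nonempty set $Z \subset \Sn$ and some $\Lambda \geq 1$ we have
$$\Lambda^{-1}\operatorname{dist}(\cdot,\,Z)^2 \leq K \leq \Lambda\operatorname{dist}(\cdot,\,Z)^2.$$
Then $\partial \Omega$ is $C^1$.
\end{thm}

\noindent This covers every nonnegative $K \in C^2(\Sn)$ that has zeros, and whose Hessian is positive definite at each of them. Step 3 below follows Caffarelli's proof of Proposition \ref{Localization}. Since the density is unbounded, that argument yields only an upper bound for the growth of the support function past the end of a segment. The first two steps provide a lower bound that contradicts it.

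\begin{proof}[{\bf Proof of Theorem \ref{Morse}}]
Suppose that some $N(q)$ has more than one element. Let $u \geq 0$ be as in Section \ref{Support}, and let $F := \{u = 0\}$. Pick an exposed point of $F$. By Proposition \ref{Localization} it corresponds to a point of $Z$.

After an affine change of the variables $X = (x,\,s) \in \R^{n-1} \times \R$, we may assume that $F \cap \{s \geq 0\} = \{0\}$ and that $F$ contains a segment of the $s$-axis. The sets $F \cap \{s \geq -a\}$ shrink to the origin as $a \rightarrow 0^+$. After a dilation we may thus assume that $\{0\} \times [-1,\,0] \subset F$, and that
\begin{equation}\label{InvSq}
c|X|^{-2} \leq Mu \leq C|X|^{-2}
\end{equation}
in a neighborhood of $F \cap \{s \geq -1\}$. The constants in this proof may depend on $u$.

As $F$ is compact, the sublevel sets of $u$ are bounded. So for small $t > 0$ the bounds (\ref{InvSq}) hold in
$$D_t := \{u < t\} \cap \{s > -1\}.$$
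Lemma \ref{Volume}(i) gives $|D_t| \leq Ct^{n/2}$. Each slice of $D_t$ is the base of a cone in $\overline{D_t}$ of height at least $\frac{1}{2}$, with vertex $(0,\,0)$ or $(0,\,-1)$. Hence
\begin{equation}\label{Slices}
\text{every slice of } D_t \text{ has area at most } Ct^{n/2}.
\end{equation}

\vspace{1mm}

{\bf Step 1: The Slice at the Endpoint.} Let $\Sigma_t := \{x : u(x,\,0) < t\}$, and let $V(t)$ be its area. We claim that
\begin{equation}\label{Small}
V(t) = o(t^{n/2}) \quad \text{as } t \rightarrow 0.
\end{equation}
Otherwise $V(t_i) \geq \delta t_i^{n/2}$ for some $\delta > 0$ and some $t_i \rightarrow 0$. By John's lemma there are affine maps $A_i$ of $\R^{n-1}$ with $A_i(B_1) \subset \frac{1}{2}\Sigma_{t_i}$ and $|\det A_i| \geq cV(t_i)$. Define
$$v_i(x,\,s) := t_i^{-1}u(A_ix,\,s) \quad \text{on } B_1 \times (-1/2,\,0).$$
The point $(A_ix,\,s)$ is the midpoint of $(2A_ix,\,0)$ and $(0,\,2s)$, so $0 \leq v_i \leq 1$. By (\ref{InvSq}),
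$$Mv_i \geq \frac{c\,(\det A_i)^2\,t_i^{-n}}{|A_ix|^2 + s^2} \geq \frac{c\,\delta^2}{|A_ix|^2 + s^2}.$$
The sets $\Sigma_{t_i}$ shrink to the origin. Hence a subsequence converges locally uniformly to a bounded convex function $v$ with
$$Mv \geq c\,\delta^2s^{-2}.$$
The functions $v(x,\,\sigma s)$, $0 < \sigma < 1$, satisfy the same inequality. A bounded convex function on an interval has limits at the endpoints. So as $\sigma \rightarrow 0$ these functions converge pointwise, hence locally uniformly, to a function of $x$ alone. The limit has zero Monge-Amp\`{e}re measure. This contradiction proves (\ref{Small}).

\vspace{1mm}

{\bf Step 2: Lower Bound.} Let
$$\phi(s) := \min_x u(x,\,s).$$
This function is convex, vanishes at $0$, and is positive for $s > 0$. We claim that for all small $T > 0$,
\begin{equation}\label{Lower}
\phi(T/2) \geq \tfrac{2}{5}\,\phi(T).
\end{equation}
Suppose that (\ref{Lower}) fails for a small $T$, and put $t = \phi(T)$. Let $\ell(s)$ be the affine function with $\ell(T/10) = 0$ and $\ell(T) = t$. Since $\ell(T/2) = \frac{4}{9}t$, the function $u - \ell$ is less than $-\frac{2}{45}t$ at some point of $\{s = T/2\}$. The convex function $\phi - \ell$ is negative at $T/2$ and zero at $T$, so it is nonnegative for $s \geq T$. As $u \geq 0$, it follows that
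$$D := \{u < \ell\} \subset D_t \cap \{T/10 < s < T\}.$$
If $(x,\,s) \in D$, then the segment from $(x,\,s)$ to $(0,\,-1)$ shows that $x/(1+s) \in \Sigma_t$. So the slices of $D$ have area at most $CV(t)$, and (\ref{InvSq}) gives $Mu(D) \leq CV(t)/T$. Lemma \ref{Volume}(ii), applied to $u - \ell$, now yields
$$t^n \leq CV(t)^2.$$
By (\ref{Small}) this is impossible for small $T$, and (\ref{Lower}) follows.

\vspace{1mm}

{\bf Step 3: Upper Bound.} Again let $T \in (0,\,1)$ be small and $t = \phi(T)$. This time we take $\ell(s) := \frac{t}{2}(1+s)$. We have $\phi(0) < \ell(0)$ and $\phi(T) \geq \ell(T)$, so
$$0 \in D := \{u < \ell\} \subset D_t \cap \{s < T\}.$$
By (\ref{Slices}), no slice of $D$ has larger area than a ball in $\R^{n-1}$ of radius $r := Ct^{\frac{n}{2(n-1)}}$. Since $|X|^{-2}$ is decreasing in $|x|$ and $n \geq 3$, we get
$$Mu(D) \leq C\int_{\{|x| < r\}}\int_{\R} \frac{ds\,dx}{|x|^2 + s^2} \leq Cr^{n-2}.$$
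Lemma \ref{Volume}(ii), applied to $u - \ell$ at the origin, gives
$$t^n \leq C\,T\,r^{n-1}\,r^{n-2} \leq C\,T\,t^{n - \frac{n}{2(n-1)}}.$$
In other words,
\begin{equation}\label{Upper}
\phi(T) \leq CT^{2 - \frac{2}{n}} \leq CT^{\frac{4}{3}}.
\end{equation}
For a fixed small $T_0$, the inequalities (\ref{Lower}) and (\ref{Upper}) imply that
$$(2/5)^i\,\phi(T_0) \leq \phi(2^{-i}T_0) \leq C\,2^{-4i/3} \quad \text{for all } i \geq 1.$$
Since $2^{-4/3} < 2/5$, this fails for large $i$. Hence every $N(q)$ is a single vector, and $\partial\Omega$ is $C^1$.
\end{proof}

\end{document}
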